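\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand\E{\mathbb{E}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\N{\mathbb{N}}
\newcommand\C{\mathbb{C}}
\newcommand\T{\mathbb{T}}
\newcommand\cL{\mathcal{L}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\bh{\mathbf{h}}
\newcommand\eps{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[The Elliott--Halberstam conjecture on average]{The Elliott--Halberstam conjecture on average over short ranges of residues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Elliott--Halberstam estimate for almost all residues $h$ in any interval of length $H$ in $[-X,X]$. The estimate has absolute values, includes every modulus $q\le X\log^{-B}X$, and saves an arbitrary power of $\log X$. On the Generalized Riemann Hypothesis (GRH), a proof of which was recently announced, one can take $H=\log^BX$. Without GRH one can take $H=X^{1/6+\eps}$. For comparison, the Barban--Davenport--Halberstam inequality reaches only moduli of size $(XH)^{1/2}$.

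On GRH we show further that \emph{every} sequence has level of distribution $1$ in almost all of $\log^BX$ consecutive residue classes. We deduce the prime tuples conjecture in progressions to moduli up to $X^{1-o(1)}$, on average over the moduli and over shifts of polylogarithmic size. We also prove a large sieve inequality for short ranges of residues, which gives Montgomery's conjecture in mean square for moduli of size $Q$ as soon as $H\ge(X/Q)^2$.

The main tool is an unconditional minor arc estimate for bilinear sums that remains valid when both variables are far longer than $H$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda$ be the von Mangoldt function, and for coprime $q$ and $h$ put
$$E(X;q,h)\coloneqq\sum_{n\le X:\,n\equiv h\ (q)}\Lambda(n)-\frac{X}{\phi(q)}.$$
GRH gives $E(X;q,h)\ll X^{1/2}\log^2X$, which says nothing once $q$ exceeds $X^{1/2}$. For larger moduli there are two standard conjectures.

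\begin{conjecture}\label{conj}
Let $A,\eps>0$ and the non-zero integer $h$ be fixed.
\begin{itemize}
\item[(i)] (Elliott--Halberstam conjecture \cite{eh}, for the residue $h$) If $Q\le X^{1-\eps}$, then
\begin{equation}\label{eh}
\sum_{q\le Q:\,(q,h)=1}\ \max_{y\le X}|E(y;q,h)|\ll X\log^{-A}X.
\end{equation}
\item[(ii)] (Montgomery's conjecture \cite{mont}, as amended in \cite{fg}) If $q\le X$ and $(q,h)=1$, then $E(X;q,h)\ll X^\eps(X/q)^{1/2}$.
\end{itemize}
\end{conjecture}

Matom\"aki, Radziwi{\l}{\l} and Tao \cite{mrt} proved the conjectured asymptotics for correlations such as $\sum_n\Lambda(n)\Lambda(n+h)$ and $\sum_n\Lambda(n)d_k(n+h)$ for most $h$ in a short range. Our aim is to do the same for Conjecture \ref{conj}. Throughout, a \emph{block of length $H$} is a set of $H$ consecutive integers.

\subsection{Prior results}

The Bombieri--Vinogradov theorem gives \eqref{eh} for $Q=X^{1/2}\log^{-B}X$, even with a maximum over $h$ inside the sum. Bombieri, Friedlander and Iwaniec \cite{bfi} reached $Q=X^{1/2+o(1)}$ with a smaller saving. One can go a power of $X$ further for moduli that factor conveniently \cite{zhang}, \cite{maynard}. As far as we know, \eqref{eh} has not been proved with $Q=X^{1/2+\delta}$ for any fixed $h\ne0$ and $\delta>0$, even on GRH. In the other direction, Friedlander and Granville \cite{fg} showed that the version with a maximum over $h$ is false for $Q=X\log^{-B}X$.

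If one averages over all residues, the Barban--Davenport--Halberstam inequality \cite[Ch.~17]{ik} treats moduli almost as large as $X$; see \cite{harper} for general sequences. Restricting that inequality to a block of length $H$ gives \eqref{eh} for most $h$ in the block when $Q\le(XH)^{1/2}\log^{-B}X$. Thus it needs about $X^{1-2\eps}$ residues to reach $Q=X^{1-\eps}$, and it does not improve on the exponent $1/2$ when $H=X^{o(1)}$.

Suppose that the absolute values in \eqref{eh} are replaced by signs that depend on $q$ but not on $h$. The sum then becomes a correlation of $\Lambda$ with one divisor-bounded function. The minor arc estimate for $\Lambda$ in \cite{mrt} applies to such correlations when $H\ge X^{8/33+\eps}$, and on GRH the method of Kaczorowski, Perelli and Pintz \cite{kpp} applies when $H$ is a power of $\log X$. In \eqref{eh}, however, the second function changes with $h$, and a minor arc estimate for $\Lambda$ is of no help.

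There has been much recent progress on correlations with a fixed shift \cite{openai}, \cite{walsh}, \cite{lww}, \cite{hlww}, \cite{hughes}. The closest statement to \eqref{eh} that we know of is \cite[Theorem 12]{hughes}. It treats a fixed residue with an arbitrary logarithmic saving, but it confines the quotient $(n-h)/q$ to a special set of products of small primes.

\subsection{New results}

A formal proof of GRH for Dirichlet $L$-functions was announced by Alp\"oge in November 2026 (see \cite[\S6.2]{guo}), and GRH is treated as a theorem in \cite{pintz}. We have not examined that proof, so we indicate every use of GRH.

\begin{theorem}[Averaged Elliott--Halberstam conjecture]\label{primes}
Let $A,\eps>0$ be fixed, and let $B$ be sufficiently large depending on $A$. Let $I\subset[-X,X]$ be a block of length $H$. Suppose that either
\begin{itemize}
\item[(i)] GRH holds and $H\ge\log^BX$, or
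\item[(ii)] $H\ge X^{1/6+\eps}$.
\end{itemize}
Then
$$\frac1H\sum_{h\in I}\ \sum_{\substack{q\le X\log^{-B}X\\(q,h)=1}}\max_{y\le X}|E(y;q,h)|\ll X\log^{-A}X.$$
\end{theorem}

Replacing $A$ by $2A$, we see that \eqref{eh} holds with $Q=X\log^{-B}X$ for all but $O(H\log^{-A}X)$ of the $h\in I$.

After a slight reduction of the level, the phenomenon has nothing to do with primes. Let $c_r$ be the Ramanujan sum, so that $1_{q|n}=\frac1q\sum_{r|q}c_r(n)$. A general sequence may be biased to small moduli, and we allow for this by defining
$$\Delta_R(f;q,h)\coloneqq\sum_{n\equiv h\ (q)}f(n)-\frac1q\sum_{r|q:\,r\le R}\ \sum_nf(n)c_r(n-h).$$
The subtracted term depends only on the distribution of $f$ to moduli at most $R$. If $q>R\ge1$ is prime, it is simply $\frac1q\sum_nf(n)$. Write $\|f\|$ for the $\ell^2$ norm, and put
$$Q_0\coloneqq X\exp(-(\log\log X)^2).$$

\begin{theorem}[Arbitrary sequences]\label{general}
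Assume GRH. Let $A>0$ be fixed, let $B$ be sufficiently large depending on $A$, and let $H,R\ge\log^BX$. Then for every $f\colon\Z\to\C$ supported on $[X,2X]$ and every block $I\subset[-X/2,X/2]$ of length $H$,
$$\frac1H\sum_{h\in I}\sum_{q\le Q_0}|\Delta_R(f;q,h)|\ll X^{1/2}\|f\|\log^{-A}X.$$
\end{theorem}

For example, the theorem applies to $\Lambda(n)\Lambda(n+j)$ for a single value of $j$. By \cite{clusters} there is a bounded $j>0$ for which this sequence has mass $\gg X\log^{-O(1)}X$ on $[X,2X]$. These prime pairs therefore have level of distribution $1$ for almost all $h$, although no asymptotic for their number is known.

If the differences are averaged too, the main term can be evaluated. Let $\Lambda_p(n)\coloneqq\frac p{p-1}1_{p\nmid n}$, and for a tuple $\bh=(h_1,\dots,h_k)$ of distinct integers let
$$\mathfrak S_q(\bh)\coloneqq\prod_p\Big(\frac1p\sum_{m=1}^p\prod_{i=1}^k\Lambda_p(qm+h_i)\Big).$$

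\begin{theorem}[Prime tuples in progressions]\label{tuples}
Assume GRH. Let $A>0$ and $k\ge2$ be fixed, let $B$ be sufficiently large depending on $A,k$, and let $H$ be an integer with $\log^BX\le H\le X^{1/2}$. Then
$$\frac1{H^k}\sum_{\substack{1\le h_1,\dots,h_k\le H\\ \mathrm{distinct}}}\ \sum_{\substack{q\le Q_0\\(q,h_1\cdots h_k)=1}}\Big|\sum_{X<qm\le2X}\prod_{i=1}^k\Lambda(qm+h_i)-\mathfrak S_q(\bh)\frac Xq\Big|\ll\frac X{\log^AX}.$$
\end{theorem}

The averaged prime tuples theorems of Balog \cite{balog} and Kawada \cite{kawada} allow a maximum over the residue, but their moduli are below $X^{1/2}$ and their shifts range up to a power of $X$.

When $H$ is a power of $X$ we obtain power savings.

\begin{theorem}[Large sieve with few residues]\label{sieve}
Let $\eps>0$ be fixed, let $1\le H\le Q\le X/4$, and let $I\subset[-X/2,X/2]$ be a block of length $H$.
\begin{itemize}
\item[(i)] Assume the Generalized Lindel\"of Hypothesis, which follows from GRH. Then for every $R\ge1$ and every $f$ supported on $[X,2X]$,
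$$\sum_{Q<q\le2Q}\sum_{h\in I}|\Delta_R(f;q,h)|^2\ll X^\eps\Big(H+\frac XQ\Big(H^{1/2}+\frac HR\Big)\Big)\|f\|^2.$$
\item[(ii)] (Averaged Montgomery conjecture) Assume GRH. Then
$$\sum_{Q<q\le2Q}\ \sum_{h\in I:\,(h,q)=1}|E(2X;q,h)-E(X;q,h)|^2\ll X^{1+\eps}\Big(H+\frac XQH^{1/2}\Big).$$
\end{itemize}
\end{theorem}

If $H\ge(X/Q)^2$, the last bound is $HX^{1+\eps}$, which is what Conjecture \ref{conj}(ii) predicts. So for $Q=X^{1-\eta}$ with $\eta$ small, square root cancellation holds in mean square over just $X^{2\eta}$ consecutive residues.

We now outline the proofs. By duality, we have to study functions of the form
$$G(n)=\sum_{h\in I}\ \sum_{q|n-h}\lambda_{q,h}$$
with arbitrary bounded $\lambda_{q,h}$. The exponential sum of $G$ is made up of pieces $\sum_{m,q}b_q(\theta)e(\theta mq)$, where $b_q(\theta)=\sum_h\lambda_{q,h}e(h\theta)$. The Type II estimate of \cite[\S7]{mrt} needs one of the two variables to be shorter than $H$. Here both may be powers of $X$ while $H$ is a power of $\log X$.

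To get around this we expand the square and pair the variables crosswise, as $u=(m,q')$ and $v=(m',q)$. The frequency $mq-m'q'$ is then the determinant of $u$ and $v$, and only determinants of size $O(H)$ matter. The vectors therefore fall into clusters of almost parallel vectors, each typically having $O(H)$ elements. In a reduced basis for a cluster, the matrix $(e(\theta\det(u,v)))$ is a tensor product of two Fourier matrices, and it has small norm when $\theta$ lies on a minor arc. This part of the argument is unconditional.

On the major arcs, Theorem \ref{primes} needs only the prime number theorem in almost all short intervals. In Theorem \ref{general} nothing is known about $f$, so we show instead that $G$ is small there, by extracting a prime factor from $m$.

The extraction of a prime factor uses Ramar\'e's identity, as in \cite{mr}. The passage from arcs to Dirichlet series follows Gallagher \cite{gallagher} and Saffari--Vaughan \cite{sv}, and the dissection at denominator $H^{1/2}$ in Sections \ref{tuples-sec} and \ref{sieve-sec} is in the spirit of \cite{kpp}. Determinant parametrizations also underlie \cite{openai}, \cite{lww}, \cite{hughes}, where they are combined with an amplifier made of small primes. We use no result from these last three papers.

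\begin{remark}
We do not prove Conjecture \ref{conj} for any specified residue, and we cannot take a maximum over all residues inside the sum over $q$. In particular we obtain nothing new on gaps between primes. The exponent $1/6$ in Theorem \ref{primes} enters only through Lemma \ref{pnt}(ii). Extending that lemma to the Guth--Maynard range \cite{gm} would replace it by $2/15$.
\end{remark}

\section{Notation and preliminaries}

We take $X$ to be large and write $\cL\coloneqq\log X$. Implied constants may depend on the parameters called fixed, but the exponent in $\cL^{O(1)}$ is absolute unless it carries a subscript. The value of $\eps$ in a factor $X^\eps$ may change from line to line. We write $n\sim N$ for $N<n\le2N$, $e(x)\coloneqq e^{2\pi ix}$ and $\T\coloneqq\R/\Z$. The distance from $\theta$ to the nearest integer is $\|\theta\|_\T$, and $d_k$ is the $k$-fold divisor function. Fractions $b/r$ are in lowest terms. For a sequence $a$ we put
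$$S_a(\theta)\coloneqq\sum_na(n)e(n\theta),\qquad \cD[a](s)\coloneqq\sum_{n\ge1}a(n)n^{-s}.$$

\subsection{Divisor sums}

If $\lambda\colon\N\to\C$ has finite support, then summing geometric series gives
\begin{equation}\label{geom}
\sum_{n\le x}(\lambda*1)(n)e(bn/r)=x\sum_{d:\,r|d}\frac{\lambda(d)}d+O\Big(r\sum_d|\lambda(d)|\Big).
\end{equation}
Put $U_q\coloneqq\frac1q\sum_{r|q:\,r>R}c_r$, so that $\Delta_R(f;q,h)=\sum_nf(n)U_q(n-h)$.

\begin{lemma}[Dual coefficients]\label{dual}
Let $\delta$ be supported on $[1,Q]$ with $Q\le X$, and put
$$\gamma(r)\coloneqq\sum_{q:\,r|q}\frac{\delta(q)}q,\qquad\lambda(d)\coloneqq d\sum_{j:\,dj>R}\mu(j)\gamma(dj).$$
Then $\lambda$ is supported on $[1,Q]$, we have $\sum_q\delta(q)U_q=\lambda*1$ on $\N$, and
\begin{equation}\label{means}
\sum_{d:\,r|d}\frac{\lambda(d)}d=\gamma(r)1_{r>R}\qquad(r\ge1).
\end{equation}
Moreover $\sup|\lambda|\ll\cL^2\sup|\delta|$, and
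\begin{equation}\label{l2}
\sum_d\frac{|\lambda(d)|^2}d+\sum_rr|\gamma(r)|^2\ll X^\eps\sum_q\frac{|\delta(q)|^2}q.
\end{equation}
\end{lemma}

\begin{proof}
We have $\sum_q\delta(q)U_q=\sum_{s>R}\gamma(s)c_s$ and $c_s(n)=\sum_{d|(s,n)}d\mu(s/d)$, which gives the first identity. The left side of \eqref{means} is $\sum_{s>R}\gamma(s)\sum_{d:\,r|d|s}\mu(s/d)$, and the inner sum is $1_{s=r}$. The supremum bound follows from $\gamma(r)\ll\cL\sup|\delta|/r$. By Cauchy--Schwarz,
$$r|\gamma(r)|^2\ll\cL\sum_{q:\,r|q}\frac{|\delta(q)|^2}q,\qquad\frac{|\lambda(d)|^2}d\ll\cL\sum_{s:\,d|s}s|\gamma(s)|^2.$$
Summing these and using the divisor bound gives \eqref{l2}.
\end{proof}

\subsection{Mean value theorems}

For $T\ge1$ and real $T_0$ one has (\cite[Theorem 2]{gallagher}, \cite[Ch.~6]{mont})
\begin{equation}\label{mvt}
\sum_{\chi\ (r)}\int_{T_0}^{T_0+T}|\cD[a\chi](\tfrac12+it)|^2\,dt\ll\sum_n(rT+n)\frac{|a(n)|^2}n.
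\end{equation}

\begin{lemma}[Arcs, short sums and Dirichlet series]\label{parseval}
Let $1/4\le Y\le X/10$, and put $\rho(t)\coloneqq\min(1,X^2/(Yt)^2)$.
\begin{itemize}
\item[(i)] For any sequence $a$ and bounded interval $J$,
$$\int_{|\beta|\le\frac1{2Y}}|S_{a1_J}(\beta)|^2\,d\beta\ll\frac1{Y^2}\int_J\Big|\sum_{x<n\le x+Y}a(n)\Big|^2dx+\sup_x\sum_{n\in J\cap(x,x+Y]}|a(n)|^2.$$
If $a$ has finite support, one may take $J=\R$ and omit the last term.
\item[(ii)] Suppose that $\Phi(x)\coloneqq\sum_{1\le n\le x}a(n)-\gamma x$ is bounded for $x>0$, where $\gamma\in\C$. Then $\cD[a]$ continues meromorphically to $\operatorname{Re}s>0$, and
$$\frac1{Y^2}\int_{X/8}^{4X}|\Phi(x+Y)-\Phi(x)|^2\,dx\ll\int_\R|\cD[a](\tfrac12+it)|^2\rho(t)\,dt.$$
\end{itemize}
\end{lemma}

\begin{proof}
For finitely supported $a$, Plancherel's theorem gives
$$\int_\R\Big|\sum_{x<n\le x+Y}a(n)\Big|^2dx=\int_\R|S_a(\beta)|^2\Big(\frac{\sin\pi Y\beta}{\pi\beta}\Big)^2d\beta.$$
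This proves (i) for $J=\R$. In general we apply it to $a1_J$. The $x$ for which $[x,x+Y]$ contains an endpoint of $J$ have measure at most $2Y$, and for them we use Cauchy--Schwarz.

In (ii), partial summation gives the continuation, together with the formula $\cD[a](s)=s\int_0^\infty\Phi(x)x^{-s-1}dx$ for $0<\operatorname{Re}s<1$. Hence for $\eta\asymp Y/X$, with $s=\frac12+it$,
\begin{align*}
\int_0^\infty|\Phi((1+\eta)x)-\Phi(x)|^2\frac{dx}{x^2}&=\frac1{2\pi}\int_\R\Big|\cD[a](s)\frac{(1+\eta)^s-1}s\Big|^2dt\\
&\ll\frac{Y^2}{X^2}\int_\R|\cD[a](s)|^2\rho(t)\,dt.
\end{align*}
Now compare both $\Phi(x)$ and $\Phi(x+Y)$ with $\Phi(x+y)$, and average over $y\in[2Y,3Y]$. This gives
$$\int_{X/8}^{4X}|\Phi(x+Y)-\Phi(x)|^2dx\ll\frac1Y\int_{X/8}^{5X}\int_Y^{3Y}|\Phi(x+y)-\Phi(x)|^2\,dy\,dx.$$
Substituting $y=\eta x$ and using the previous bound proves (ii).
\end{proof}

\subsection{Primes in short intervals}

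On GRH, the explicit formula gives the standard bound
\begin{equation}\label{grh}
\sum_{p\sim P}\chi(p)p^{-1/2-it}\ll\frac{P^{1/2}}{1+|t|}+\log^2(X+|t|)
\end{equation}
for $2\le P\le3X$ and every character $\chi$ of modulus at most $X$. We also need known bounds for
$$\mathcal V(b/r,Y)\coloneqq\frac1{Y^2}\int_0^{3X}\Big|\sum_{x<n\le x+Y}\Lambda(n)e(bn/r)-\frac{\mu(r)}{\phi(r)}Y\Big|^2dx.$$

\begin{lemma}\label{pnt}
Let $1\le Y\le X^{1/2}$, and let $C,\eps>0$ be fixed.
\begin{itemize}
\item[(i)] On GRH, $\mathcal V(b/r,Y)\ll rX\cL^{O(1)}/Y$ for $r\le X$.
\item[(ii)] Unconditionally, $\mathcal V(b/r,Y)\ll X\cL^{-C}$ for $r\le\cL^C$ and $Y\ge X^{1/6+\eps}$.
\end{itemize}
\end{lemma}

\begin{proof}
On GRH, Selberg's theorem \cite{selberg}, in its version for characters (see \cite{prachar}, \cite{kpp}), gives
$$\int_0^{3X}\Big|\sum_{x<n\le x+Y}\Lambda(n)\chi(n)-1_{\chi=\chi_0}Y\Big|^2dx\ll XY\cL^{O(1)}$$
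for each $\chi$ modulo $r$. For $(n,r)=1$ we have
\begin{equation}\label{gauss}
e(n/r)=\frac1{\phi(r)}\sum_{\chi\ (r)}\tau(\overline\chi)\chi(n),\qquad|\tau(\overline\chi)|\le r^{1/2},\qquad\tau(\chi_0)=\mu(r).
\end{equation}
The $O(\cL^2)$ prime powers that are not coprime to $r$ contribute $O(\cL^{O(1)}/Y)$ to $\mathcal V$, so (i) follows.

For (ii) we use \cite[Theorem 1.1]{kouk}, with the zero density exponent $12/5+\eps$ recorded there. It gives
$$\int_{N}^{2N}\max_{(c,r)=1}\Big|\sum_{x<p\le x+Y:\,p\equiv c\ (r)}\log p-\frac Y{\phi(r)}\Big|\,dx\ll NY\cL^{-C'}$$
for any fixed $C'$ and $X\cL^{-C-2}\le N\le3X$. Sum over $c$ and over dyadic $N$. The trivial bound $O(Y\cL)$ for the short sums lets us pass from $L^1$ to $L^2$, and it also disposes of the smaller $x$. Higher prime powers are negligible.
\end{proof}

Given $W\ge\cL$, we use the model
$$\Lambda^\sharp\coloneqq\sum_{s\le W}\frac{\mu(s)}{\phi(s)}c_s.$$
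It is a combination of additive characters with denominators at most $W$, and the absolute values of the coefficients sum to at most $W$. Hence $|\Lambda^\sharp|\le W$, and
$$\sum_{x<n\le x+Y}\Lambda^\sharp(n)e(bn/r)=1_{r\le W}\frac{\mu(r)}{\phi(r)}Y+O(rW^2).$$
So if $f=(\Lambda-\Lambda^\sharp)1_J$ for an interval $J\subset[0,3X]$, and $1\le Y\le X^{1/2}$, then Lemma \ref{parseval}(i) gives
\begin{equation}\label{model}
\int_{|\beta|\le\frac1{2Y}}|S_f(b/r+\beta)|^2d\beta\ll\mathcal V(b/r,Y)+\frac{X1_{r>W}}{\phi(r)^2}+\frac{Xr^2W^4}{Y^2}+YW^2.
\end{equation}

\section{Applying the circle method}

Fix a smooth function $V\colon\R\to[0,1]$ that is supported on $[1/4,3]$ and equals $1$ on $[1/2,5/2]$. There is a Schwartz function $\widetilde V$ such that
\begin{equation}\label{mellin}
V(y)=\int_\R\widetilde V(u)y^{-iu}\,du\qquad(y>0).
\end{equation}
Write $g_\lambda(n)\coloneqq V(n/X)(\lambda*1)(n)$. Given a block $I$ of length $H$ and a sequence $\lambda_h$ for each $h\in I$, put
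\begin{equation}\label{G}
G(n)\coloneqq\sum_{h\in I}g_{\lambda_h}(n-h),\qquad\text{so that}\qquad S_G(\theta)=\sum_{h\in I}e(h\theta)S_{g_{\lambda_h}}(\theta).
\end{equation}
If $f$ is supported on $[X,2X]$ and $I\subset[-X/2,X/2]$, then
\begin{equation}\label{pairing}
\sum_{h\in I}\sum_d\lambda_h(d)\sum_{n\equiv h\ (d)}f(n)=\sum_nf(n)G(n)=\int_\T S_f(-\theta)S_G(\theta)\,d\theta.
\end{equation}
For $W\ge2$, define the major and minor arcs by
$$\mathfrak M\coloneqq\bigcup_{r\le W}\ \bigcup_{(b,r)=1}\Big[\frac br-\frac WH,\frac br+\frac WH\Big]\subset\T,\qquad\mathfrak m\coloneqq\T\setminus\mathfrak M.$$

\begin{proposition}[Major arc estimate]\label{major}
Assume GRH. Let $C\ge1$ be fixed, let $D$ be sufficiently large depending on $C$, and let $\cL^D\le Y\le X^{1/2}$. Let $\lambda$ be supported on $[1,Q_0]$ with $|\lambda|\le1$. If $r\le\cL^C$ and $\sum_{d:\,r|d}\lambda(d)/d=0$, then
$$\int_{|\beta|\le\frac1{2Y}}|S_{g_\lambda}(b/r+\beta)|^2\,d\beta\ll X\cL^{-C}.$$
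\end{proposition}

\begin{proposition}[Minor arc estimate]\label{minor}
Let $W\ge2$ and $W^3\le H\le X^{1/2}$. Suppose that each $\lambda_h$ is supported on $[1,X/(16W)]$ with $|\lambda_h|\le1$. Then, unconditionally,
$$\int_{\mathfrak m}|S_G(\theta)|^2\,d\theta\ll\frac{H^2X\cL^3}W.$$
\end{proposition}

These are proved in Sections \ref{major-sec} and \ref{minor-sec}. We first deduce Theorems \ref{general} and \ref{primes}. In both we may take $H$ to be the least admissible integer $H_0$, because a longer block is a union of $O(H/H_0)$ blocks of length $H_0$.

\begin{proof}[Proof of Theorem \ref{general}]
Take $H=\lceil\cL^B\rceil$ and $W\coloneqq\cL^{2A+7}$. Choose $\delta_h(q)$ of modulus one with $|\Delta_R(f;q,h)|=\delta_h(q)\Delta_R(f;q,h)$ for $q\le Q_0$. Let $\lambda_h\ll\cL^2$ be the sequence that Lemma \ref{dual} attaches to $\delta_h$. By \eqref{pairing},
$$\sum_{h\in I}\sum_{q\le Q_0}|\Delta_R(f;q,h)|\le\|f\|\,\|G\|,$$
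so it suffices to show that $\int_\T|S_G|^2\ll H^2X\cL^{-2A}$. Proposition \ref{minor} gives this bound on $\mathfrak m$.

For large $B$ we have $R\ge W$, so \eqref{means} vanishes for all $r\le W$. We may therefore apply Proposition \ref{major} to a suitable multiple of each $\lambda_h$, with $Y=H/(2W)$ and $C=6A+18$. There are at most $W^2$ major arcs, so the triangle inequality in \eqref{G} gives
$$\int_{\mathfrak M}|S_G|^2\ll W^2H^2X\cL^{4-C}=H^2X\cL^{-2A}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{primes}]
We begin with a general inequality. Let $f$ and $I$ be as in \eqref{pairing}, and let $W,H$ be as in Proposition \ref{minor}. If $|\lambda_h|\le1$, then $|g_{\lambda_h}|\le d_2$, so that $\|G\|^2\ll H^2X\cL^3$. Take the $\lambda_h(q)$ to be suitable phases, and apply Cauchy--Schwarz in \eqref{pairing} separately on $\mathfrak m$ and $\mathfrak M$. This gives
\begin{equation}\label{transfer}
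\frac1H\sum_{h\in I}\sum_{q\le\frac X{16W}}\Big|\sum_{n\equiv h\ (q)}f(n)\Big|\ll X^{1/2}\cL^{3/2}\Big(\frac{\|f\|^2}W+\int_{\mathfrak M}|S_f|^2\Big)^{1/2}.
\end{equation}

Now let $I$ be as in the theorem. We may assume that $\eps<1/10$, and that $H=\lceil\cL^B\rceil$ in case (i) and $H=\lceil X^{1/6+\eps}\rceil$ in case (ii). Put
$$Q\coloneqq X\cL^{-B},\qquad K\coloneqq\lceil\cL^{A+2}\rceil,\qquad W\coloneqq\cL^{4A+8},$$
and cut $(0,X]$ into $K$ intervals $J$ of equal length. Since $\Lambda\ge0$,
$$\max_{y\le X}|E(y;q,h)|\le\frac X{K\phi(q)}+\sum_J\Big|\sum_{n\in J:\,n\equiv h\ (q)}\Lambda(n)-\frac{|J|}{\phi(q)}\Big|.$$
The first term is acceptable after summing over $q$. Fix $h_0\in I$. The $O(1)$ intervals within $X/K$ of $h_0$ contribute $O(X\cL^2/K+Q\cL)$ for each $h$, by the bound $\Lambda\le\cL$, and this is acceptable too. It remains to show that every other $J$ contributes $O(X\cL^{-2A-2})$ on average over $h$.

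Let $f\coloneqq(\Lambda-\Lambda^\sharp)1_J$. The classical large sieve gives $\|\Lambda^\sharp1_J\|^2\ll X\sum_{s\le W}1/\phi(s)$, so $\|f\|^2\ll X\cL$. Apply \eqref{model} with $Y=H/(2W)$, together with the relevant part of Lemma \ref{pnt}. If $B$ is large, each major arc contributes $O(X/W^3)$, so $\int_{\mathfrak M}|S_f|^2\ll X/W$.

Let $X'\in[X/K,2X]$ be the distance from $h_0$ to $J$. One of the two maps $n\mapsto\pm(n-h_0)$ sends $J$ into $[X',2X']$ and $I$ into $[-H,H]$. It preserves congruences, $\|f\|$ and $\int_{\mathfrak M}|S_f|^2$. We can thus apply \eqref{transfer} at the scale $X'$, and we obtain
$$\frac1H\sum_{h\in I}\sum_{q\le Q}\Big|\sum_{n\equiv h\ (q)}f(n)\Big|\ll X\cL^2W^{-1/2}=X\cL^{-2A-2}.$$

Finally, let $(h,q)=1$. Then $c_s(h)=\mu(s)$ for $s|q$, and summing geometric series for $s\nmid q$ gives
$$\sum_{n\in J:\,n\equiv h\ (q)}\Lambda^\sharp(n)=\frac{|J|}q\sum_{s|q:\,s\le W}\frac{\mu^2(s)}{\phi(s)}+O(W^2).$$
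Without the condition $s\le W$ the main term would be $|J|/\phi(q)$. After summing over $q\le Q$, the total error is $O(X\cL/W+QW^2)$, which is acceptable.
\end{proof}

\section{Major arc estimates}\label{major-sec}

Here we prove Proposition \ref{major}. Put $Z\coloneqq\cL^D$, so that $r<Z\le Y$, and let $a(n)\coloneqq g_\lambda(n)e(bn/r)$. By Lemma \ref{parseval}, with $J=\R$ and $\gamma=0$, it suffices to show that
\begin{equation}\label{target}
\int_\R|\cD[a](\tfrac12+it)|^2\rho(t)\,dt\ll\frac{r^2X\cL^{O(1)}}Z.
\end{equation}
We shall use the following consequence of \eqref{mvt} and dyadic decomposition. If $\alpha$ is supported on $[1,N]$, then uniformly in $u$,
\begin{equation}\label{wmvt}
\int_\R|\cD[\alpha](\tfrac12+it+iu)|^2\rho(t)\log^4(X+|t|)\,dt\ll\cL^4\Big(\frac XY+N\Big)\sum_n\frac{|\alpha(n)|^2}n.
\end{equation}

\subsection{Low frequencies}

By hypothesis the main term in \eqref{geom} vanishes. Partial summation then gives $\cD[a](\frac12+it)\ll rZQ_0X^{-1/2}$ for $|t|\le2Z$. This range contributes $O(r^2Z^3Q_0^2/X)$ to \eqref{target}, which is acceptable because $X/Q_0$ exceeds every fixed power of $\cL$.

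\subsection{Extracting a prime factor}

Let $\omega_Z(m)$ be the number of distinct primes $p>Z$ dividing $m$, and put
$$w(m)\coloneqq\sum_{m=pl:\,p>Z}\frac1{1+\omega_Z(l)}.$$
There are $\omega_Z(m)$ terms, each at most $1/\omega_Z(m)$, so $0\le w\le1$. Furthermore $w(m)=1$ unless $m$ has no prime factor above $Z$, or $p^2|m$ for some $p>Z$.

Split $a=a'+a''$ according to $\lambda*1=\lambda*(1-w)+\lambda*w$. Only factorizations $n=dm$ with $M_0\le m\le3X$ occur, where $M_0\coloneqq X/(4Q_0)$. Let $\mathcal X$ be the set of $m$ in this range with $w(m)\ne1$. Then
$$\|a'\|^2\le\sum_{m\in\mathcal X}\ \sum_{n\le3X:\,m|n}d_2(n)\ll X\cL\sum_{m\in\mathcal X}\frac{d_2(m)}m.$$
The $m$ divisible by some $p^2$ with $p>Z$ contribute $O(\cL^2/Z)$ to the last sum. For the others we use Rankin's trick with $\eta\coloneqq D/\log\cL$. We have $M_0^{-\eta}\ll1/Z$, and $p^\eta\le\exp(D^2)$ for $p\le Z$. So these $m$ contribute at most
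$$M_0^{-\eta}\prod_{p\le Z}(1-p^{\eta-1})^{-2}\ll\frac{(\log Z)^{O_D(1)}}Z\ll\frac\cL Z.$$
Thus $\|a'\|^2\ll X\cL^3/Z$, and by \eqref{wmvt} the contribution of $a'$ to \eqref{target} is acceptable.

\subsection{High frequencies}

It remains to treat $a''$ for $|t|\ge2Z$. We have $(\lambda*w)(n)=\sum_{n=pl:\,p>Z}\alpha(l)$, where $\alpha\coloneqq\lambda*\frac1{1+\omega_Z}$ satisfies $|\alpha|\le d_2$. Sort the primes into ranges $p\sim P$ with $Z\le P\le3X$, and into reduced classes $p\equiv c\ (r)$. By \eqref{mellin}, $\cD[a''](\frac12+it)$ is then a sum of $O(r\cL)$ integrals
\begin{equation}\label{piece}
\int_\R\widetilde V(u)X^{iu}\mathcal P(t+u)\mathcal N(t+u)\,du,
\end{equation}
where
$$\mathcal P(t)\coloneqq\sum_{p\sim P:\,p\equiv c\ (r)}p^{-1/2-it},\qquad\mathcal N(t)\coloneqq\sum_{l\le3X/P}\alpha(l)e(bcl/r)l^{-1/2-it}.$$

By orthogonality of characters, $\mathcal P$ obeys the bound \eqref{grh}. We pair the first term of that bound with the trivial estimate $\mathcal N\ll(X/P)^{1/2}\cL$, and the second term with \eqref{wmvt}. This gives
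$$\int_{|t|\ge Z}|\mathcal P(t)\mathcal N(t)|^2\rho(t)\,dt\ll\frac{X\cL^2}Z+\cL^{O(1)}\Big(\frac XY+\frac XP\Big)\ll\frac{X\cL^{O(1)}}Z.$$
If $|t|\ge2Z$ and $|u|\le Z$, then $|t+u|\ge Z$ and $\rho(t)\ll\rho(t+u)$. So the last estimate controls the part $|u|\le Z$ of \eqref{piece}.

For the remaining $u$, note that $\mathcal P\mathcal N$ has length at most $6X$ and coefficients bounded by $d_3$. Hence \eqref{wmvt} gives $\int|\mathcal P\mathcal N(t+u)|^2\rho(t)\,dt\ll X\cL^{O(1)}$, while $\int_{|u|>Z}|\widetilde V(u)|\,du\ll1/Z$.

By Minkowski's inequality, each integral \eqref{piece} therefore has squared norm $O(X\cL^{O(1)}/Z)$ in $L^2(\{|t|\ge2Z\},\rho(t)\,dt)$. Adding the $O(r\cL)$ pieces gives \eqref{target}, and Proposition \ref{major} follows.

\section{Minor arc estimates}\label{minor-sec}

Proposition \ref{minor} will follow from the next estimate, in which there is no upper bound on $M$ or $N$.

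\begin{proposition}[Bilinear sums of any length]\label{bilinear}
Let $W\ge2$, $H\ge W^3$ and $M,N\ge W$. Let $I$ be a block of length $H$, and let $|\alpha_m|,|\beta_{n,h}|\le1$. Then
$$\int_{\mathfrak m}\Big|\sum_{h\in I}\sum_{m\sim M}\sum_{n\sim N}\alpha_m\beta_{n,h}e(\theta(mn+h))\Big|^2d\theta\ll\frac{H^2MN\log(HMN)}W.$$
\end{proposition}

\begin{proof}[Deduction of Proposition \ref{minor}]
We have
$$S_G(\theta)=\sum_{h\in I}\sum_{d,m}\lambda_h(d)V(dm/X)e(\theta(dm+h)).$$
If $d\le W$ and $\theta\in\mathfrak m$, then $\|d\theta\|_\T>dW/H$. The sum over $m$ is $O(1/\|d\theta\|_\T)$, so its norm in $L^2(\mathfrak m)$ is $O((H/(dW))^{1/2})$. The terms with $d\le W$ thus have total norm $O(H^{3/2})$, which is acceptable as $HW\le X$.

Split the other $d$ into $O(\cL)$ ranges $d\sim N$ with $W\le N\le X/(16W)$. In each of them $X/(8N)<m\le3X/N$, so $m$ lies in one of five ranges $m\sim M$ with $M\ge W$ and $MN\asymp X$. We separate the variables in $V(dm/X)$ by \eqref{mellin}. By Proposition \ref{bilinear}, each piece has norm $O(H(X\cL/W)^{1/2})$ in $L^2(\mathfrak m)$. The triangle inequality completes the deduction.
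\end{proof}

The rest of this section proves Proposition \ref{bilinear}.

\subsection{Determinants and clusters}

Let $\cB\coloneqq\{u\in\Z^2:u_1\sim M,\ u_2\sim N\}$ and $u\wedge v\coloneqq u_1v_2-u_2v_1$. For $u\in\cB$ put
$$F_u(\theta)\coloneqq\alpha_{u_1}\sum_{h\in I}\overline{\beta_{u_2,h}}\,e(-h\theta).$$
Expand the square with variables $m,n$ and $m',n'$, and set $u=(m,n')$ and $v=(m',n)$. The integrand becomes
$$\Sigma(\theta)\coloneqq\sum_{u,v\in\cB}F_u(\theta)\overline{F_v(\theta)}\,e(\theta\,u\wedge v)\ge0.$$
From now on we use only two facts about the $F_u$: we have $\int_\T|F_u|^2\le H$, and $F_u\overline{F_v}$ is a trigonometric polynomial of degree less than $H$. Interchanging the two coordinates merely changes the sign of $u\wedge v$, and this sign plays no role below. So we may assume that $M\le N$.

Let $\kappa$ be the convolution of the Fej\'er kernel $\frac1H|\sum_{h=1}^He(h\theta)|^2$ with the indicator function of $\mathfrak m+[-\frac1{2H},\frac1{2H}]$. It is a trigonometric polynomial of degree less than $H$, with $0\le\kappa\le1$ everywhere and $\kappa\gg1$ on $\mathfrak m$. It suffices to bound $\int_\T\kappa\Sigma$.

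Every $\theta\in\T$ satisfies at least one of the following:
\begin{itemize}
\item[(a)] $\kappa(\theta)\ll1/W$;
\item[(b)] $\|\theta-b/r\|_\T\le1/r^2$ for some $b/r$ with $W<r\le2H/W$.
\end{itemize}
Indeed, if $\theta$ has distance at least $W/(2H)$ from $\mathfrak m$, then (a) follows from the decay of the Fej\'er kernel. Otherwise, Dirichlet's theorem provides $r\le2H/W$ with $\|\theta-b/r\|_\T\le W/(2Hr)$. Then $b/r$ is within $W/H$ of a point of $\mathfrak m$, which forces $r>W$.

Partition $\cB$ by slope into the clusters
$$\cB_j\coloneqq\Big\{u\in\cB:\ \xi_j\le\frac{u_2}{u_1}<\xi_{j+1}\Big\},\qquad\xi_j\coloneqq\frac{2Hj}{M^2},$$
and let $\cB_j^+\coloneqq\cB_{j-1}\cup\cB_j\cup\cB_{j+1}$. Let $u\in\cB_j$ and $v\in\cB$. Since $|u\wedge v|=u_1v_1|u_2/u_1-v_2/v_1|$, we have $|u\wedge v|\le16H$ if $v\in\cB_j^+$, and $|u\wedge v|\ge2H$ otherwise. In the second case the pair $(u,v)$ contributes nothing to $\int\kappa\Sigma$, because $\kappa F_u\overline{F_v}$ has degree less than $2H$. Hence
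\begin{equation}\label{local}
\int_\T\kappa\Sigma=\sum_j\int_\T\kappa(\theta)\sum_{u\in\cB_j}\sum_{v\in\cB_j^+}F_u(\theta)\overline{F_v(\theta)}\,e(\theta\,u\wedge v)\,d\theta.
\end{equation}

The set $\cB_j^+$ lies in the unit ball of the norm
$$|z|_j\coloneqq\max\Big(\frac{|z_1|}{2M},\ \frac{M|z_2-\xi_jz_1|}{8H}\Big),$$
and this ball has area $64H$. Gauss reduction for the corresponding Euclidean norm gives a basis $w,w'$ of $\Z^2$, depending on $j$, such that
$$|w|_j\le|w'|_j,\qquad|w|_j|w'|_j\asymp\frac1H,\qquad|xw+x'w'|_j\asymp|x||w|_j+|x'||w'|_j.$$
Call $j$ \emph{regular} if $|w|_j\ge W/(8H)$, and \emph{irregular} otherwise.

\subsection{Regular clusters}

Let $j$ be regular. The points of $\cB_j^+$ have the form $xw+x'w'$ with $|x|\le K$ and $|x'|\le K'$, where
$$KK'\asymp H,\qquad W\ll K'\le K\ll H/W.$$
In particular $\#\cB_j^+\ll H$. If $u=xw+x'w'$ and $v=yw+y'w'$, then $u\wedge v=\pm(xy'-x'y)$, with a sign depending only on $j$. So, after reordering the columns, the matrix
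$$\mathcal A_j(\theta)\coloneqq\big(e(\theta\,u\wedge v)\big)_{u,v\in\cB_j^+}$$
is a submatrix of the tensor product of $(e(\pm\theta xy'))_{x,y'}$ and $(e(\mp\theta x'y))_{x',y}$. These two factors are adjoint to each other, so they have the same operator norm. The square of that norm is at most the largest absolute row sum of the Gram matrix. Thus
$$\|\mathcal A_j(\theta)\|_{\mathrm{op}}\ll\sum_{|l|\le2K'}\min\Big(K,\frac1{\|l\theta\|_\T}\Big).$$
In case (b), Vinogradov's lemma \cite[Ch.~13]{ik} bounds this by
$$\ll\Big(\frac{K'}r+1\Big)(K+r\log2r)\ll\frac{H\log H}W.$$
In case (a) we use the trivial bound $O(H)$. In both cases $\kappa(\theta)\|\mathcal A_j(\theta)\|_{\mathrm{op}}\ll(H/W)\log H$. The regular $j$ therefore contribute to \eqref{local}
$$\ll\frac{H\log H}W\sum_j\sum_{u\in\cB_j^+}\int_\T|F_u|^2\ll\frac{H^2MN\log H}W.$$

\subsection{Irregular clusters}

These are rare enough to be estimated trivially. If $j$ is irregular, the primitive vector $w$ satisfies
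$$|w_1|<\frac{MW}{4H},\qquad|w_2-\xi_jw_1|<\frac WM\le1.$$
In particular $w_1\ne0$, and we may assume that $w_1\ge1$. For $u\in\cB_j$ we get
$$|u\wedge w|\le u_1|w_2-\xi_jw_1|+w_1|u_2-\xi_ju_1|\le4W,$$
and hence $|w_2|\ll w_1N/M$.

Given $w$ and the value of $u\wedge w$, the vector $u$ is determined modulo $\Z w$, which leaves $O(M/w_1)$ choices in $\cB$. Since $M\le N$, the number of $u$ lying in irregular clusters is
$$\ll\sum_{1\le w_1\le MW/H}\frac{w_1N}M\cdot W\cdot\frac M{w_1}\ll\frac{MNW^2}H.$$

Next let $u\in\cB$, and let $g$ be the greatest common divisor of $u_1$ and $u_2$. The $v\in\cB$ with $|u\wedge v|\le16H$ lie in $O(H/g+1)$ cosets of $\Z\cdot(u/g)$, and each coset has $O(g)$ points in $\cB$. So there are $O(H+g)$ such $v$. The sum of $g$ over all $u\in\cB$ is at most $\sum_{g\le2M}g\cdot4MN/g^2\ll MN\log2M$.

The irregular $j$ thus account for $O(MN(W^2+\log2M))$ pairs $(u,v)$ in \eqref{local}. Each pair contributes at most $\int_\T|F_uF_v|\le H$. As $W^3\le H$, the total is $O(H^2MN\log(2M)/W)$. This proves Proposition \ref{bilinear}, and completes the proofs of Theorems \ref{primes} and \ref{general}.

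\section{Prime tuples in progressions}\label{tuples-sec}

In this section and the next we use the following consequence of Dirichlet's theorem. Every arc of length $1/H$ is contained in an arc
\begin{equation}\label{farey}
\Big[\frac br-\frac1{2Y},\frac br+\frac1{2Y}\Big]\qquad\text{with}\qquad r\le H^{1/2},\quad Y=\frac{rH^{1/2}}4.
\end{equation}

We now prove Theorem \ref{tuples}. Take $R\coloneqq\cL^{B_0}$ and $W\coloneqq\cL^{B_1}$, where $B_0$, $B_1$ and $B$ are chosen in this order, each sufficiently large. For a function $F$ on $\Z$ write $F_\bh(n)\coloneqq\prod_iF(n+h_i)$. Let $\E$ denote the mean value of a periodic function.

Fix the differences $h_i-h_1$. Apply Theorem \ref{general}, with $A+k$ in place of $A$, to the function $1_{(X,2X]}(n)\prod_i\Lambda(n+h_i-h_1)$ and the residue $h=h_1$, and then sum over the differences. This shows that, with acceptable total error, we may replace $1_{q|n}$ by $\frac1q\sum_{r|q:\,r\le R}c_r(n)$ in $\sum_{n\sim X}1_{q|n}\Lambda_\bh(n)$. Here we have moved the range of $n$ by $h_1$, which costs $O(HX^\eps)$ for each $\bh$ after summing over $q$.

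We make the same replacement in the main term. Let
$$\nu\coloneqq\prod_{p\le X}\Lambda_p=\sum_{s|\Pi}\frac{\mu(s)}{\phi(s)}c_s,\qquad\Pi\coloneqq\prod_{p\le X}p,$$
so that $0\le\nu\ll\cL$. The factors of $\mathfrak S_q(\bh)$ with $p>X$ are $1+O(p^{-2})$, whence
$$\mathfrak S_q(\bh)=q\,\E(1_{q|n}\nu_\bh)+O(\cL^k/X)=\sum_{r|q}\E(c_r\nu_\bh)+O(\cL^k/X).$$
The mean $\E(c_r\nu_\bh)$ factors over the primes, and it vanishes unless $r$ is squarefree. If $p|r$, then $p\nmid h_1\cdots h_k$, and the factor at $p$ is
$$\prod_i\Lambda_p(h_i)-\E\prod_i\Lambda_p(n+h_i)\ll\frac1p.$$
So $\E(c_r\nu_\bh)\ll\cL^kr^{-1/2}$. After multiplying by $X/q$ and summing over $q$, the terms with $r>R$ contribute $O(X\cL^{k+1}R^{-1/2})$, which is acceptable. It now suffices to show, for each $r\le R$, that
\begin{equation}\label{smallmod}
\frac1{H^k}\sum_{1\le h_1,\dots,h_k\le H}\Big|\frac1X\sum_{n\sim X}c_r(n)\Lambda_\bh(n)-\E(c_r\nu_\bh)\Big|\ll\cL^{-A-2}.
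\end{equation}

We replace the factors $\Lambda$ by $\Lambda^\sharp$ one at a time. Expanding the Ramanujan sums gives $\Lambda^\sharp(n)\ll\cL\sum_{d|n:\,d\le W}1$, so the $2k$-th moment of $\Lambda^\sharp$ is $O(\cL^{O_k(1)})$ for both of the averages in \eqref{smallmod}. Let $f\coloneqq(\Lambda-\Lambda^\sharp)1_{[0,3X]}$. Let $F$ be the product of $c_r1_{(X,2X]}$ and the other $k-1$ factors, so that $\|F\|\ll RX^{1/2}\cL^{O_k(1)}$. For suitable phases $\delta_h$, Cauchy--Schwarz and Plancherel give
\begin{align*}
\sum_{h=1}^H\Big|\sum_nF(n)f(n+h)\Big|&\le\|F\|\Big(\int_\T|S_f(\theta)|^2\Big|\sum_{h=1}^H\delta_he(-h\theta)\Big|^2d\theta\Big)^{1/2}\\
&\ll H\|F\|\Big(\sup_{\mathfrak a}\int_{\mathfrak a}|S_f|^2\Big)^{1/2},
\end{align*}
where $\mathfrak a$ runs over arcs of length $1/H$. For the second step, cut $\T$ into $H$ such arcs. By the classical large sieve, the maxima of $|\sum_h\delta_he(-h\theta)|^2$ on these arcs sum to $O(H^2)$. By \eqref{farey}, \eqref{model} and Lemma \ref{pnt}(i),
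$$\int_{\mathfrak a}|S_f|^2\ll\frac{X\cL^{O(1)}}{H^{1/2}}+\frac XW+\frac{XW^4}H+HW^2\ll\frac XW.$$
So each replacement changes \eqref{smallmod} by $O(R\cL^{O_k(1)}W^{-1/2})$, which is acceptable.

The same argument, with Parseval's identity for periodic functions, replaces each factor $\nu$ by $\Lambda^\sharp$. Indeed, the squares of the Fourier coefficients of $\nu-\Lambda^\sharp$ at the frequencies in $\mathfrak a$ sum to at most
$$\sum_{s|\Pi:\,s>W}\frac{s/H+1}{\phi(s)^2}\ll\frac\cL H+\frac1W\ll\frac1W.$$

Finally, $c_r\Lambda^\sharp_\bh$ is a combination of additive characters with denominators at most $RW^k$, and the absolute values of the coefficients sum to at most $RW^k$. Its two averages therefore differ by $O(R^2W^{2k}/X)$. This proves \eqref{smallmod} and Theorem \ref{tuples}.

\section{A large sieve with few residues}\label{sieve-sec}

We now prove Theorem \ref{sieve}. For $\delta$ supported on $q\sim Q$, put $g[\delta]\coloneqq1_{[X/2,3X]}\sum_q\delta(q)U_q$.

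\begin{lemma}\label{arc}
Under the hypotheses of Theorem \ref{sieve}(i), every arc $\mathfrak a$ of length $1/H$ satisfies
$$\int_{\mathfrak a}|S_{g[\delta]}|^2\ll\mathcal K\|\delta\|^2,\qquad\mathcal K\coloneqq X^\eps\Big(1+\frac XQ\Big(\frac1{H^{1/2}}+\frac1R\Big)\Big).$$
\end{lemma}

\begin{proof}
Normalize so that $\|\delta\|=1$. Let $\lambda$ and $\gamma$ be as in Lemma \ref{dual}, so that both sums on the left of \eqref{l2} are $O(X^\eps/Q)$. Take $b/r$ and $Y$ from \eqref{farey}, and note that $1/4\le Y\le Q/4$. Put $a(n)\coloneqq(\lambda*1)(n)e(bn/r)$. By \eqref{geom} and \eqref{means}, Lemma \ref{parseval}(ii) applies with the constant $\gamma(r)1_{r>R}$. The two parts of that lemma give
\begin{equation}\label{three}
\int_{\mathfrak a}|S_{g[\delta]}|^2\ll\int_\R|\cD[a](\tfrac12+it)|^2\rho(t)\,dt+X|\gamma(r)|^21_{r>R}+\sup_{0\le x\le3X}\sum_{x<n\le x+Y}|a(n)|^2.
\end{equation}
The second term is $O(X^{1+\eps}/(QR))$. By Cauchy--Schwarz and the divisor bound, the third is $\ll X^\eps\sum_{d\le2Q}|\lambda(d)|^2(Y/d+1)\ll X^\eps$.

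For the first term, write $n=dm$, and put $r_1\coloneqq(d,r)$, $r_2\coloneqq(m,r/r_1)$ and $r_3\coloneqq r/(r_1r_2)$. With $d=r_1d'$ and $m=r_2m'$ we have $e(bn/r)=e(bd'm'/r_3)$, where $(d',r_2r_3)=(m',r_3)=1$. By \eqref{gauss},
$$\cD[a](s)=\sum_{r_1r_2r_3=r}\frac{(r_1r_2)^{-s}}{\phi(r_3)}\sum_{\chi\ (r_3)}\tau(\overline\chi)\chi(b)L(s,\chi)\sum_{(d',r_2)=1}\frac{\lambda(r_1d')\chi(d')}{(d')^s},$$
first for $\operatorname{Re}s>1$ and then by continuation. The Lindel\"of hypothesis gives $L(\frac12+it,\chi)\ll(r(2+|t|))^\eps$. So Cauchy--Schwarz and \eqref{mvt} show that, for $T\ge1$,
$$\int_{-T}^T|\cD[a](\tfrac12+it)|^2dt\ll(rT)^\eps(rT+Q)\sum_d\frac{|\lambda(d)|^2}d\ll(XT)^\eps\Big(\frac{rT}Q+1\Big).$$
Apply this with $T=2^jX/Y$ for $j\ge0$, and note that $rX/Y=4X/H^{1/2}$. Because of the weight $\rho$ the sum over $j$ converges, and the first term in \eqref{three} is $\ll X^\eps(1+X/(QH^{1/2}))$.
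\end{proof}

\begin{proof}[Proof of Theorem \ref{sieve}(i)]
Write $I=\{h_0+i:0\le i<H\}$. By duality it suffices to show that, for any sequences $\delta_i$ supported on $q\sim Q$, the function $G(n)\coloneqq\sum_ig[\delta_i](n-h_0-i)$ satisfies
$$\|G\|^2\ll H\mathcal K\sum_i\|\delta_i\|^2.$$
For $0\le j<H$ and $l\ge0$ put $\delta^{j,l}\coloneqq\sum_i(i/H)^le(ij/H)\delta_i$. Orthogonality gives
$$\sum_j\|\delta^{j,l}\|^2\le H\sum_i\|\delta_i\|^2.$$
If $\theta=j/H+\beta$ with $|\beta|\le1/(2H)$, then expanding $e(i\beta)$ in its Taylor series gives
$$|S_G(\theta)|\le\sum_{l\ge0}\frac{\pi^l}{l!}|S_{g[\delta^{j,l}]}(\theta)|.$$
Apply Cauchy--Schwarz in $l$, use Lemma \ref{arc} on each of the $H$ arcs, and sum over $j$. This gives the required bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sieve}(ii)]
Take $f=\Lambda1_{(X,2X]}$ and $R=H^{1/2}$ in part (i). If $(h,r)=1$, then GRH gives
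$$\sum_nf(n)c_r(n-h)=\sum_{d|r}d\mu(r/d)\sum_{n\equiv h\ (d)}f(n)=\frac{\mu^2(r)}{\phi(r)}X+O(rX^{1/2+\eps}).$$
Since $\sum_{r|q}\mu^2(r)/\phi(r)=q/\phi(q)$, it follows that for $q\sim Q$ and $(h,q)=1$,
$$E(2X;q,h)-E(X;q,h)=\Delta_R(f;q,h)+O\Big(\frac{X^\eps}Q\Big(\frac XR+RX^{1/2}\Big)\Big).$$
The squares of the error terms sum to $O(X^\eps(X^2/Q+H^2X/Q))$. As $H\le Q$, this is within the claimed bound.
\end{proof}

\end{document}
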